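\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage[mathscr]{eucal}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{probs}[thm]{Problems}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cc}[1]{{\mathscr #1}}
\newcommand{\alga}{{\bf A}}
\newcommand{\algb}{{\bf B}}
\newcommand{\algd}{{\bf D}}
\newcommand{\algq}{{\bf Q}}
\newcommand{\dig}{\longrightarrow}
\DeclareMathOperator{\csp}{CSP}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sol}{Sol}
\DeclareMathOperator{\conn}{Con}

\title[Succinct constraints over Taylor algebras]{A constraint satisfaction problem algorithm for succinct constraints over Taylor algebras}
\author{Claude}
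\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bulatov and Zhuk proved that the constraint satisfaction problem over a finite idempotent algebra, $\alga$, can be solved in polynomial time when $\alga$ has a Taylor operation. Their algorithms read each constraint as a table of tuples. A constraint of large arity is often given instead by an automaton, a decision diagram, or a propagation routine, and its table may be exponentially longer than its description. We show that the Taylor condition is still the dividing line. Suppose all we may do with a constraint is ask whether it meets a given product of subsets of $A$. If $\alga$ has a Taylor operation, we give a polynomial time algorithm. If it has none, exponentially many questions are needed, even for two constraints. The algorithm extends Payne's method of solving an instance through a distinguished solution of a quotient, and combines it with a structure theorem of Zhuk. As applications, we prove the dichotomy for automatic constraint satisfaction problems on every finite domain, and we extend the tractability theorem for valued constraints to succinct cost functions.
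\end{abstract}

\maketitle

\section{Introduction}

Colouring a graph, satisfying a boolean formula, and solving linear equations over a finite field are all problems of one kind. There is a finite set, $X$, of variables, a finite set, $D$, of values, and a list of constraints. Each constraint names a tuple of variables and a relation $R\subseteq D^r$, and we look for a map $X\to D$ that sends each of these tuples into its relation. When the relations must come from a fixed set, $\Gamma$, the resulting decision problem is called $\csp(\Gamma)$.

Schaefer \cite{schaefer} showed that $\csp(\Gamma)$ is in ${\bf P}$ or is ${\bf NP}$-complete when $|D|=2$, and Feder and Vardi \cite{fv} conjectured the same for every finite $D$. Bulatov, Jeavons, and Krokhin \cite{bjk} reduced the conjecture to the case where $\Gamma$ consists of subuniverses of powers of a finite idempotent algebra, $\alga$. They proved hardness when $\alga$ has no Taylor operation. In 2017, Bulatov \cite{bulatov17} and Zhuk \cite{zhuk20} completed the proof by giving polynomial time algorithms when it has one.

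In these theorems a relation is a table of its tuples. If the arities are bounded, this convention is harmless. If they are not, it hides a good deal. The equation $x_1+\dots+x_r=0$ takes one line to write down, but its table over $\bb{Z}_2$ has $2^{r-1}$ rows. In constraint programming, a constraint of large arity is normally handed to the solver as a propagation routine \cite{bhhw}. Chen and Grohe \cite{cg} began a systematic study of succinct constraints, presented as unions of products or as decision diagrams. More recently, Bulatov, Gong, Khoussainov, and Wang \cite{bgkw} introduced the \emph{automatic} constraint satisfaction problem, in which a relation of arity $r$ is the set of words of length $r$ accepted by a finite automaton. They extended Schaefer's theorem to this setting and treated some particular polymorphisms on larger domains. Kalampakas \cite{kalampakas} treated automatic constraints with few subpowers.

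To our knowledge, it has remained open whether the dichotomy theorem holds for these presentations on general finite domains. Neither of the two algorithms answers the question as it stands. Bulatov's tests the tuples of a constraint one at a time, and Zhuk's replaces a constraint by weaker ones computed from its table.

This paper answers the question for all such presentations at once. A \emph{list query} to a relation $R\subseteq D^r$ names subsets $L_1,\dots,L_r\subseteq D$ and asks whether
$$R\cap(L_1\times\dots\times L_r)\neq\varnothing.$$
This is the test needed to enforce arc consistency on a single constraint, and it is easy for each presentation mentioned above. The \emph{size} of an instance is the number of variables plus the sum of the arities of its constraints. It does not count tuples. Our main result is the following.

\begin{thm}\label{mainthm}
Let $\alga$ be a finite idempotent algebra. Consider instances whose relations are subuniverses of powers of $\alga$, of any arity, and can be accessed only through list queries.
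\begin{enumerate}
\item If $\alga$ has a Taylor term operation, there is a deterministic algorithm which finds a solution, or reports that there is none, using a number of steps and queries polynomial in the size of the instance.
\item Otherwise, every algorithm which decides the existence of a solution with error probability at most $1/3$ needs $\Omega(2^n)$ queries on instances with $n$ variables and two constraints.
\end{enumerate}
\end{thm}

Part (2) is unconditional. From part (1) we obtain the dichotomy for concrete presentations, with no assumption of idempotence.

\begin{cor}\label{maincor}
Let $\Gamma$ be a possibly infinite set of relations on a finite set, $D$.
\begin{enumerate}
\item If $\Gamma$ has a Siggers polymorphism, then $\csp(\Gamma)$ is in ${\bf P}$ when each constraint is presented by a nondeterministic finite automaton, an ordered decision diagram, a union of products, or a context-free grammar. The same holds for any presentation in which list queries take polynomial time. The presentations are part of the input, and the algorithm does not depend on $\Gamma$.
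\item Otherwise, $\csp(\Gamma_0)$ is ${\bf NP}$-complete for some finite $\Gamma_0\subseteq\Gamma$.
\end{enumerate}
In particular, the automatic constraint satisfaction problem of every regular language is in ${\bf P}$ or is ${\bf NP}$-complete.
\end{cor}

Corollary~\ref{valuedcor} extends the algorithm to valued constraints, such as those computed by weighted automata.

The idea behind the algorithm comes from Payne \cite{payne}, who built on Bulatov's work on $2$-semilattices \cite{bulatov06}. Payne considers algebras with a $2$-semilattice quotient. He finds a solution of the quotient instance, called a \emph{Bulatov solution}, which can be reached by a directed walk from every other one. Solutions of the original instance move along such walks, so only the fibre over the Bulatov solution has to be searched. This suits our problem, since restricting a constraint to one fibre is something a list query can do.

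Our quotient is an arbitrary Taylor algebra, and the fibre over a Bulatov solution need not contain a solution. What moves along a walk is instead a group, which records how much freedom there is within a fibre. This group is largest over a Bulatov solution. Modulo that group, the obstruction to lifting a solution of the quotient is a homomorphism into an abelian group, and we show that its image is spanned by polynomially many values. This reduces an instance to its quotient by ``central'' congruences, and is the main new step.

The other ingredients have the following sources. Separating central from non-central domains, and recursing through quotients by monoliths, follows the outline of \cite{bulatov17}. There the central case is handled by a retraction technique due to Mar\'oti; see also \cite{mmmp}. The forks we use come from Bulatov and Dalmau \cite{bd}. For non-central domains we rely on a deep theorem of Zhuk \cite{zhuk24}, which we quote. Thus we strengthen the dichotomy theorem, but we do not give an independent proof of it.

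Section~\ref{algebrasection} collects the algebra we need, and Section~\ref{cspsection} describes instances and the consistency conditions that list queries can enforce. Section~\ref{centralsection} introduces central algebras and forks. Section~\ref{zhuksection} states Zhuk's theorem and applies it, and Section~\ref{bulatovsection} treats Bulatov solutions. Theorem~\ref{mainthm} is proved in Section~\ref{mainsection}, and the corollaries in Section~\ref{corsection}.

\section{Algebra}\label{algebrasection}

An algebra is written in bold and its universe in italics. An operation is \emph{idempotent} if $f(x,\dots,x)\approx x$, and an algebra is idempotent if all its operations are. In an idempotent algebra, singletons and congruence classes are subuniverses. The equality relation on $B$ is $0_B$, and a congruence is \emph{proper} if it is not $B^2$. A finite algebra with at least two elements is \emph{subdirectly irreducible} if it has a least nonzero congruence, called its \emph{monolith}. If it is not, then it has nonzero congruences $\alpha$ and $\beta$ with $\alpha\cap\beta=0_B$. A \emph{polymorphism} of a set of relations is an operation which, applied coordinatewise, preserves each of them.

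An idempotent operation, $t$, is a \emph{Taylor operation} if, for each position $i$, it satisfies an identity $t(u_1,\dots,u_r)\approx t(v_1,\dots,v_r)$ in the variables $x,y$ with $u_i\neq v_i$. A \emph{weak near-unanimity operation} is an idempotent operation, $w$, with
$$w(y,x,\dots,x)\approx w(x,y,x,\dots,x)\approx\dots\approx w(x,\dots,x,y).$$
It is \emph{special} if also $w(x,\dots,x,w(x,\dots,x,y))\approx w(x,\dots,x,y)$. A \emph{Siggers operation} is one satisfying $s(a,r,e,a)\approx s(r,a,r,e)$. It need not be idempotent, but if it is, then it is a Taylor operation.

\begin{thm}\label{taylorfacts}
Let $\alga$ be a finite idempotent algebra.
\begin{enumerate}
\item If $\alga$ has a Taylor term operation, then it has a special weak near-unanimity term operation of some arity $k\geq3$ \cite{mm}, and it has a Siggers term operation \cite{siggers,kmm}.
\item Otherwise, some subalgebra of $\alga$ has a two-element quotient on which every operation is a projection \cite{taylor,bj}.
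\end{enumerate}
\end{thm}

Until the end of the proof of Theorem~\ref{mainthm}(1), we fix $\alga$ and a special weak near-unanimity term operation, $w$, of arity $k\geq3$. We discard all other operations, which can only add subuniverses. Let $\cc{K}$ be the class of quotients of subalgebras of $(A;w)$. Up to isomorphism it is finite and closed under taking subalgebras and quotients. Any information about its members can therefore be built into an algorithm.

A finite abelian group, $V$, with $(k-1)V=0$ will be regarded as an idempotent algebra with $w(v_1,\dots,v_k)=v_1+\dots+v_k$. We call such an algebra \emph{linear}. The \emph{direction} of a coset $v+H$ is the subgroup $H$.

\begin{lem}\label{cosets}
Every nonempty subuniverse of a linear algebra is a coset.
\end{lem}

\begin{proof}
Translations are automorphisms because $kv=v$, so we may assume the subuniverse contains $0$. It is then closed under $u+v=w(u,v,0,\dots,0)$. Being finite, it is a subgroup.
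\end{proof}

The next definition adapts the digraph of a $2$-semilattice, used in \cite{bulatov06,payne}, to the operation $w$.

\begin{dfn}
Let $\algb=(B;w)$ be finite. Write $a\dig b$ if $b=w(c_1,\dots,c_k)$ for some $c_1,\dots,c_k\in B$, at least one of which is $a$. A subset of $B$ is \emph{closed} if it contains the out-neighbours of its members.
\end{dfn}

\begin{lem}\label{sink}
There is a least nonempty closed subset, $B'$, of $B$. For every $a\in B$ and $b\in B'$, there is a directed walk from $a$ to $b$.
\end{lem}

\begin{proof}
Two nonempty closed sets intersect, since if one contains $a$ and the other $b$, then both contain $w(a,b,\dots,b)$. Their intersection is closed, so by finiteness there is a least nonempty closed set. The set of vertices reachable from $a$ is nonempty and closed, so it contains $B'$.
\end{proof}

\section{Constraint satisfaction problems}\label{cspsection}

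\subsection{Instances and list queries}
Our algorithm changes the sets of values as it runs, so each variable is given its own.

\begin{dfn}
An \emph{instance}, $\cc{I}$, consists of a finite set, $X$, of variables, an algebra $\algd_x\in\cc{K}$ for each $x\in X$, and finitely many \emph{constraints} $(X_j,R_j)$. Here the \emph{scope}, $X_j$, is a nonempty subset of $X$, and $R_j$ is a subuniverse of $\prod_{x\in X_j}\algd_x$. As in \cite{payne}, $\algd_x$ is called the \emph{potato} of $x$. A \emph{solution} is an element of $\prod_{x\in X}D_x$ whose restriction to $X_j$ lies in $R_j$ for every $j$. The solutions form a subuniverse, $\sol(\cc{I})$, which is \emph{subdirect} if $\pr_x\sol(\cc{I})=D_x$ for every $x$.
\end{dfn}

The instances of Theorem~\ref{mainthm} are easily put in this form. If a variable is repeated within a constraint, we give each further occurrence a new variable and tie it to the old one by an equality constraint.

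We will build new instances in the following ways.
\begin{enumerate}
\item A \emph{restriction} replaces each $D_x$ by a subuniverse, $L_x$, and each $R_j$ by $R_j\cap\prod_{x\in X_j}L_x$. If some $L_x$ is empty, there is no solution.
\item The \emph{projection} $\cc{I}|_W$, for $W\subseteq X$, has variables $W$ and the constraints $(X_j\cap W,\pr_{X_j\cap W}R_j)$ for which $X_j\cap W\neq\varnothing$.
\item The \emph{quotient} $\cc{I}/\mu$, for a family of congruences $\mu=(\mu_x:x\in X)$, replaces $\algd_x$ by $\algd_x/\mu_x$ and each $R_j$ by its image.
\item \emph{Splitting} $x$ along congruences with $\alpha\cap\beta=0_{D_x}$ replaces $x$ by two variables with potatoes $\algd_x/\alpha$ and $\algd_x/\beta$. In every relation, an entry $a$ at $x$ becomes the pair $(a/\alpha,a/\beta)$. We also constrain the two new variables to take a pair of this form. The solutions before and after splitting are in bijection.
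\item \emph{Doubling} along $W\subseteq X$ takes two copies of $\cc{I}$ which share exactly the variables in $W$.
\item We may add explicitly given constraints of arity at most two.
\end{enumerate}
In each case, a list query to a new relation can be answered with at most one list query to an old relation. We take preimages of the lists, intersect lists which refer to the same coordinate, and use the whole potato at any coordinate which has been projected away.

We will also use the usual self-reduction. An algorithm which decides the restrictions of $\cc{I}$ can compute $\pr_x\sol(\cc{I})$ by restricting $D_x$ to each of its singletons. It can then find a solution by fixing the variables one at a time. In the same way, list queries can find a tuple of a relation within given lists.

\subsection{Consistency and irreducibility}\label{consistencysection}
The following notions are from \cite{zhuk20,zhuk24}.

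\begin{dfn}
A \emph{path} from $x$ to $y$ is a sequence $x=z_0,C_1,z_1,\dots,C_\ell,z_\ell=y$, where $C_i$ is a constraint whose scope contains the variables $z_{i-1}$ and $z_i$. It \emph{connects} $a$ to $b$ if there are values $a=a_0,a_1,\dots,a_\ell=b$ such that each $C_i$ has a tuple with $a_{i-1}$ at $z_{i-1}$ and $a_i$ at $z_i$. An instance is
\begin{enumerate}
\item \emph{cycle-consistent} if every relation projects onto the potato of each of its variables, and every path from a variable, $x$, to itself connects each $a\in D_x$ to itself;
\item \emph{linked} if, for every $x$ and all $a,b\in D_x$, some path from $x$ to $x$ connects $a$ to $b$;
\item \emph{fragmented} if there are two variables with no path between them;
\item \emph{irreducible} if the following holds. Whenever $\cc{J}$ is an instance whose constraints are projections of its constraints onto subsets of their scopes, and $\cc{J}$ is neither fragmented nor linked, $\sol(\cc{J})$ is subdirect.
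\end{enumerate}
\end{dfn}

Given $\cc{I}$, we run $(2,3)$-consistency checking as follows. For $x,y\in X$, start with the set $R_{xy}$ of all $(a,b)\in D_x\times D_y$ such that $a=b$ if $x=y$, and every constraint containing $x$ and $y$ has a tuple with $a$ at $x$ and $b$ at $y$. List queries compute these sets. Then, for as long as anything changes, replace some $R_{xy}$ by $R_{xy}\cap(R_{xz}\circ R_{zy})$ and replace $R_{yx}$ by the inverse of the result. This takes polynomial time. The final sets are subuniverses, and every solution, $s$, has $(s(x),s(y))\in R_{xy}$.

We call $\cc{I}$ \emph{consistent} if $R_{xx}=0_{D_x}$ for all $x$ at the end. In that case each $R_{xy}$ projects onto both potatoes, since $R_{xx}\subseteq R_{xy}\circ R_{yx}$ and $R_{yy}\subseteq R_{yx}\circ R_{xy}$. We let $\cc{I}^+$ be $\cc{I}$ together with the constraints $(\{x,y\},R_{xy})$ for $x\neq y$. It has the same solutions as $\cc{I}$. Note that we do not intersect the original relations with the $R_{xy}$, since list queries might not be able to simulate the result.

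\begin{lem}\label{paths}
If $\cc{I}$ is consistent, then every path from $x$ to $y$ in $\cc{I}^+$ connects $a$ to $b$ whenever $(a,b)\in R_{xy}$. In particular, $\cc{I}^+$ is cycle-consistent.
\end{lem}

\begin{proof}
If a constraint of $\cc{I}^+$ contains $z$ and $y$, which may be equal, then its projection onto $(z,y)$ contains $R_{zy}$. The first statement follows by induction on the length of the path, using $R_{xy}\subseteq R_{xz}\circ R_{zy}$ with $z$ the next to last variable. The second follows from $R_{xx}=0_{D_x}$.
\end{proof}

The test for irreducibility below is Zhuk's, arranged like the decomposition in \cite[Section~5]{payne}. Suppose $\cc{I}$ is consistent, $x\in X$, and $\sigma$ is a proper congruence on $\algd_x$. Define
$$W(x,\sigma)=\{y\in X:(c,a),(c,a')\in R_{yx}\text{ implies }(a,a')\in\sigma\}.$$

\begin{lem}\label{irreducible}
Let $\cc{I}$ be consistent, with potatoes of size at most $m$.
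\begin{enumerate}
\item For $W=W(x,\sigma)$ and $y\in W$, the set $\pr_y\sol(\cc{I}^+|_W)$ can be computed by deciding $|D_y|$ restrictions of $\cc{I}^+|_W$, all of whose potatoes have size less than $m$.
\item If $\sol(\cc{I}^+|_{W(x,\sigma)})$ is subdirect for all $x$ and all proper $\sigma$, then $\cc{I}^+$ is irreducible.
\end{enumerate}
\end{lem}

\begin{proof}
For $z\in W$, the relation $R_{zx}$ induces a surjective homomorphism $\varphi_z:\algd_z\to\algd_x/\sigma$. Every solution, $s$, of $\cc{I}^+|_W$ has $\varphi_z(s(z))=s(x)/\sigma$ for all $z\in W$. To look for a solution with $s(y)=c$, we may therefore restrict $D_y$ to $\{c\}$ and every other $D_z$ to $\varphi_z^{-1}(\varphi_y(c))$. These are proper subuniverses because $\sigma$ is proper. This proves (1).

For (2), let $\cc{J}$ consist of projections of constraints of $\cc{I}^+$, and suppose it is neither fragmented nor linked. A path in $\cc{J}$ connects the same pairs as the corresponding path in $\cc{I}^+$. Choose $x$ at which linkedness fails, and let $\sigma$ be the set of pairs connected by some path from $x$ to $x$ in $\cc{J}$. This is an equivalence relation other than $D_x^2$. The pairs connected by one such path form a subuniverse, which is reflexive by Lemma~\ref{paths}. Hence any $k$ pairs in $\sigma$ are connected by a single path, obtained by concatenation, and $\sigma$ is a congruence.

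Let $y$ be a variable of $\cc{J}$, and take a path from $y$ to $x$ in $\cc{J}$. If $(c,a),(c,a')\in R_{yx}$, this path connects $c$ to both $a$ and $a'$ by Lemma~\ref{paths}, so $(a,a')\in\sigma$. Thus all variables of $\cc{J}$ lie in $W(x,\sigma)$. Every solution of $\cc{I}^+|_{W(x,\sigma)}$ then restricts to a solution of $\cc{J}$, so $\sol(\cc{J})$ is subdirect.
\end{proof}

\section{Central algebras and forks}\label{centralsection}

\begin{dfn}\label{centraldfn}
An algebra $\algb\in\cc{K}$ is \emph{central} if there are a reflexive and symmetric subuniverse $\tau\neq0_B$ of $\algb^2$, a prime $p$ dividing $k-1$, and a homomorphism $\zeta:\tau\to\bb{Z}_p$ such that $\zeta(a,b)=0$ exactly when $a=b$.
\end{dfn}

\begin{lem}\label{centrallem}
In Definition~\ref{centraldfn}, $\tau$ is a congruence, and $\zeta(a,c)=\zeta(a,b)+\zeta(b,c)$ whenever $a,b,c$ lie in one $\tau$-class. For each $a$, the map $b\mapsto\zeta(a,b)$ embeds the class of $a$ in $\bb{Z}_p$.
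\end{lem}

\begin{proof}
Write $a\cdot b=w(a,b,\dots,b)$. If $(a,b)\in\tau$, then applying $w$ to $(a,a),(a,b),\dots,(a,b)$ gives $(a,a\cdot b)\in\tau$, and
$$\zeta(a,a\cdot b)=(k-1)\zeta(a,b)=0.$$
Hence $a\cdot b=a$. Now suppose $(a,b),(b,c)\in\tau$. Applying $w$ to the pairs $(a,b),(b,c),(b,b),\dots,(b,b)$ gives $(a\cdot b,c\cdot b)$ by the weak near-unanimity identities. Since $\tau$ is symmetric, this pair is $(a,c)$. So $\tau$ is transitive and $\zeta(a,c)=\zeta(a,b)+\zeta(b,c)$. The map $b\mapsto\zeta(a,b)$ is a homomorphism by idempotence. It is injective because $\zeta(a,b)=\zeta(a,c)$ forces $\zeta(b,c)=0$.
\end{proof}

The operation $\cdot$ in this proof is the first projection on each $\tau$-class, and a similar calculation shows that $a\cdot b$ depends only on $a$ and the class of $b$. These are the two properties used in \cite{payne} to move solutions between fibres. Unlike there, nothing is assumed about the quotient.

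\begin{dfn}
Let $Q\subseteq B_1\times\dots\times B_n$. A triple $(i,a,b)$ is a \emph{fork} of $Q$ if there are $q,q'\in Q$ which agree on the coordinates before $i$ and have $q_i=a$ and $q'_i=b$. We allow $a=b$. A subset $G\subseteq Q$ \emph{witnesses the forks} of $Q$ if it has the same forks as $Q$.
\end{dfn}

Such a set can be chosen with at most $2\sum_i|B_i|^2$ elements. In the presence of a Maltsev operation it generates $Q$ \cite{bd}. With only a weak near-unanimity operation it need not, but it does generate every linear image of $Q$.

\begin{lem}\label{forklem}
Let $\algq\leq\algb_1\times\dots\times\algb_n$ with each $\algb_i\in\cc{K}$, and let $G$ witness the forks of $Q$. If $h$ is a homomorphism from $\algq$ to a linear algebra, then $h(Q)$ is the least coset containing $h(G)$.
\end{lem}

\begin{proof}
Let $U$ be the direction of that coset. Since $h(Q)$ is a coset by Lemma~\ref{cosets}, it is enough to show that $h(q)-h(q')\in U$ for all $q,q'\in Q$. We prove, by downward induction on $i$, that this holds whenever $q$ and $q'$ agree on the first $i$ coordinates. The case $i=n$ is trivial.

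Assume the statement for $i\geq1$, and let $q$ and $q'$ agree before $i$, with $q_i=a$ and $q'_i=b$. Choose $g,g'\in G$ which agree before $i$ and have $g_i=a$ and $g'_i=b$. Set
$$u=w(q,g',g,\dots,g)\qquad\text{and}\qquad u'=w(q',g,g,\dots,g).$$
These elements of $Q$ agree before $i$. They also agree at $i$, since $w(a,b,a,\dots,a)=w(b,a,\dots,a)$. Therefore $U$ contains
$$h(u)-h(u')=\big(h(q)-h(q')\big)+\big(h(g')-h(g)\big).$$
It also contains $h(g')-h(g)$, so it contains $h(q)-h(q')$.
\end{proof}

\section{Zhuk's work from \cite{zhuk24}}\label{zhuksection}

In this section we quote the structure theorem we need, and use it to remove monoliths from potatoes which are not central. A relation is \emph{stable} under a congruence, $\sigma$, at a coordinate if changing that entry of a tuple within its $\sigma$-class never leaves the relation.

\begin{dfn}
A congruence, $\sigma$, on $\algb\in\cc{K}$ is \emph{perfect linear} if the following hold.
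\begin{enumerate}
\item Among the subuniverses of $\algb^2$ which properly contain $\sigma$ and are stable under $\sigma$ at both coordinates, there is a least one, $\sigma^*$.
\item For some prime $p$ dividing $k-1$, there is a subuniverse, $T$, of $\algb\times\algb\times\bb{Z}_p$ with $\pr_{1,2}T=\sigma^*$, such that every $(a,b,c)\in T$ has $c=0$ exactly when $(a,b)\in\sigma$.
\end{enumerate}
\end{dfn}

\begin{dfn}\label{coveringdfn}
An instance $\cc{J}$ is an \emph{expanded covering} of $\cc{I}$ if there is a map, $\pi$, from the variables of $\cc{J}$ to those of $\cc{I}$, preserving potatoes, such that each constraint of $\cc{J}$ is of one of two kinds.
\begin{enumerate}
\item The map $\pi$ sends its scope injectively into the scope of a constraint $(X_j,R_j)$ of $\cc{I}$, and $r\circ\pi$ satisfies it for every $r\in R_j$.
\item The map $\pi$ is constant on its scope, and its relation contains all constant tuples.
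\end{enumerate}
\end{dfn}

\begin{thm}[Zhuk \cite{zhuk24}]\label{zhukthm}
Let $\cc{I}$ be a cycle-consistent irreducible instance with no solution. Then $\cc{I}$ has an expanded covering, $\cc{J}$, such that $\sol(\cc{J})$ is not subdirect, and each constraint of $\cc{J}$ is stable at each of its variables, $y$, under some perfect linear congruence on $\algd_y$.
\end{thm}

This combines statements from the proof of the dichotomy theorem in \cite{zhuk24}, which is carried out for finite algebras with a special weak near-unanimity operation. We explain how it is read off, in the terminology of that paper. An instance with no solution can be weakened to a \emph{crucial} instance, $\cc{I}_0$. Weakenings are expanded coverings, and expanded coverings inherit cycle-consistency and irreducibility. Apply Zhuk's main inductive theorem to $\cc{I}_0$ and the trivial reduction $D^{(1)}=D$. It says that either $\cc{I}_0$ is \emph{connected}, of linear type, and has a subdirect solution set, or some expanded covering of $\cc{I}_0$ has a linked connected subinstance, $\cc{J}$, whose solution set is not subdirect. The first alternative is impossible since $\cc{I}_0$ has no solution. Each constraint, $C$, of a connected instance is rectangular, which means it is stable at each variable $y$ under its induced congruence $\conn(C,y)$. Zhuk's lemma on cycle-consistent connected instances says that, when the instance is linked, every $\conn(C,y)$ is perfect linear. Finally, $\cc{J}$ is an expanded covering of $\cc{I}$ directly from Definition~\ref{coveringdfn}.

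\begin{lem}\label{perfectcentral}
If $0_B$ is perfect linear, then $\algb$ is central.
\end{lem}

\begin{proof}
Let $\tau=0_B^*$. Its inverse is also a subuniverse properly containing $0_B$, so $\tau$ is symmetric by minimality. For $(a,b)\in\tau$, the set of $c$ with $(a,b,c)\in T$ is a coset in $\bb{Z}_p$. It cannot contain both $0$ and a nonzero element, so it is a singleton. Thus $T$ is the graph of the required homomorphism $\zeta$.
\end{proof}

\begin{prop}\label{noncentralprop}
Let $\cc{I}$ be cycle-consistent and irreducible, and let $Y$ be a set of variables whose potatoes are subdirectly irreducible and not central. Let $\mu_x$ be the monolith of $\algd_x$ for $x\in Y$, and let $\mu_x=0_{D_x}$ otherwise. If $\sol(\cc{I}/\mu)$ is subdirect, then $\cc{I}$ has a solution.
\end{prop}

\begin{proof}
Suppose not, and take $\cc{J}$ and $\pi$ from Theorem~\ref{zhukthm}. If $x\in Y$, then every perfect linear congruence on $\algd_x$ is nonzero by Lemma~\ref{perfectcentral}, and so it contains $\mu_x$. Hence every constraint of $\cc{J}$ is stable under $\mu_{\pi(y)}$ at each of its variables $y$.

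Fix a variable, $y$, of $\cc{J}$ and a value $a\in D_y$. Choose $q\in\sol(\cc{I}/\mu)$ with $a\in q(\pi(y))$. For every $x$, choose $s(x)\in q(x)$, taking $s(\pi(y))=a$. We claim that $s\circ\pi$ is a solution of $\cc{J}$. It satisfies the constraints of the second kind because it is constant on their scopes. Consider a constraint of the first kind, associated with $(X_j,R_j)$. Since $q$ is a solution of the quotient, some $r\in R_j$ has $r(x)\in q(x)$ for all $x\in X_j$. Now $r\circ\pi$ satisfies the constraint, and by stability so does $s\circ\pi$.

As $y$ and $a$ were arbitrary, $\sol(\cc{J})$ is subdirect. This is a contradiction.
\end{proof}

The hypothesis on the quotient concerns the values of single variables, and not the tuples of any constraint. This is what will allow us to check it.

\section{Bulatov solutions}\label{bulatovsection}

We now deal with central potatoes. The first step is to find a solution which can be reached from all others. Recall the notation $B'$ from Lemma~\ref{sink}.

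\begin{dfn}\label{bulatovdfn}
Let $Q\neq\varnothing$ be the set of solutions of an instance with variables $x_1,\dots,x_n$. Set $Q_0=Q$. For $i=1,\dots,n$, choose
$$a_i\in(\pr_{x_i}Q_{i-1})'$$
and let $Q_i=\{q\in Q_{i-1}:q(x_i)=a_i\}$. Here the digraph is that of the algebra $\pr_{x_i}\algq_{i-1}$. The unique element of $Q_n$ is called a \emph{Bulatov solution}.
\end{dfn}

Each $Q_i$ is the set of solutions of a restriction. A Bulatov solution can therefore be found by deciding linearly many restrictions of the instance.

\begin{lem}\label{bulatovlem}
If $q^*$ is a Bulatov solution, then there is a directed walk in $\algq$ from every $q\in Q$ to $q^*$.
\end{lem}

\begin{proof}
By Lemma~\ref{sink}, it suffices to show that $Q'\cap Q_i\neq\varnothing$ for all $i$. This is clear for $i=0$. Suppose $Q'\cap Q_{i-1}$ is nonempty. It is closed in $\algq_{i-1}$. Its projection onto $x_i$ is then closed in $\pr_{x_i}\algq_{i-1}$, since the other arguments of $w$ can be lifted to $Q_{i-1}$. This projection therefore contains $(\pr_{x_i}Q_{i-1})'$, and in particular $a_i$. So $Q'\cap Q_i\neq\varnothing$.
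\end{proof}

For the rest of the section, fix an instance, $\cc{I}$, and a set, $Z$, of variables with central potatoes. For $x\in Z$, let $\mu_x$, $p_x$, and $\zeta_x$ be the congruence, prime, and homomorphism from Definition~\ref{centraldfn}. For $x\notin Z$, let $\mu_x=0_{D_x}$. Set $Q=\sol(\cc{I}/\mu)$, and assume it is nonempty. Let $V$ be the linear algebra
$$V=\prod_j\ \prod_{x\in X_j\cap Z}\bb{Z}_{p_x}.$$

\begin{dfn}
A \emph{near solution} is a tuple $(s,(r_j)_j)$ with $s\in\prod_{x\in X}D_x$ and $r_j\in R_j$, such that $(s(x),r_j(x))\in\mu_x$ for all $j$ and all $x\in X_j$. It \emph{passes through} the element $q\in Q$ given by $q(x)=s(x)/\mu_x$. Its \emph{error} is
$$\big(\zeta_x(s(x),r_j(x))\big)_{j,\ x\in X_j\cap Z}\in V.$$
Let $E$ be the set of all errors, and let $E_q$ be the set of errors of near solutions passing through $q$.
\end{dfn}

A near solution has error $0$ exactly when each $r_j$ is the restriction of $s$. Hence $\cc{I}$ has a solution if and only if $0\in E$. The near solutions form an algebra, on which the error is a homomorphism. Those passing through a given $q\in Q$ form a nonempty subuniverse. By Lemma~\ref{cosets}, $E$ and all the $E_q$ are cosets. We write $H_q$ for the direction of $E_q$. Applying $w$ to near solutions gives
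\begin{equation}\label{sumeq}
E_{q_1}+\dots+E_{q_k}\subseteq E_{w(q_1,\dots,q_k)}\qquad(q_1,\dots,q_k\in Q).
\end{equation}

The next lemma takes the place of Payne's lemma that solutions move across arrows.

\begin{lem}\label{arrowlem}
If $q\dig q'$ in $\algq$, then $H_q\subseteq H_{q'}$. Consequently, if $q^*$ is a Bulatov solution of $\cc{I}/\mu$, then $H_q\subseteq H_{q^*}$ for every $q\in Q$.
\end{lem}

\begin{proof}
Write $q'=w(q_1,\dots,q_k)$ with $q$ among the $q_i$. The left side of \eqref{sumeq} is a coset with direction $H_{q_1}+\dots+H_{q_k}\supseteq H_q$, and it is contained in $E_{q'}$. This proves the first statement. The second follows from Lemma~\ref{bulatovlem}.
\end{proof}

\begin{prop}\label{centralprop}
Let $q^*$ be a Bulatov solution of $\cc{I}/\mu$, and let $G$ witness the forks of $Q$. Choose $v_g\in E_g$ for each $g\in G$, and fix $g_0\in G$. Then
\begin{equation}\label{erroreq}
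E=v_{g_0}+H_{q^*}+\langle v_g-v_{g_0}:g\in G\rangle.
\end{equation}
\end{prop}

\begin{proof}
Put $H=H_{q^*}$. By Lemma~\ref{arrowlem}, each $E_q$ lies in a single coset of $H$, which we call $h(q)$. By \eqref{sumeq}, the map $h:\algq\to V/H$ is a homomorphism. Since $E$ is the union of the $E_q$, its image in $V/H$ is $h(Q)$. By Lemma~\ref{forklem}, this is the least coset containing the elements $v_g+H$. Finally, $E$ is a coset containing $E_{q^*}$, so its direction contains $H$. It is therefore the full preimage of $h(Q)$, which is the right side of \eqref{erroreq}.
\end{proof}

\begin{lem}\label{fibrelem}
Given $q\in Q$, an element of $E_q$ and generators for $H_q$ can be found in polynomial time using list queries.
\end{lem}

\begin{proof}
Choose $s_0(x)\in q(x)$ for every $x$. For $x\in Z$, use Lemma~\ref{centrallem} to identify the class $q(x)$ with a subgroup of $\bb{Z}_{p_x}$, by $b\mapsto\zeta_x(s_0(x),b)$. Under this identification, $\zeta_x(a,b)=b-a$. For $x\notin Z$ the class $q(x)$ is a singleton, which we identify with the zero group. The fibre
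$$F_j=R_j\cap\prod_{x\in X_j}q(x)$$
is a nonempty subuniverse of a linear algebra, so it is a coset.

Use list queries to find $r\in F_j$, and order $X_j$. For each $x\in X_j$ and $a\in q(x)$, find a tuple $r^{x,a}\in F_j$ which agrees with $r$ before $x$ and has $a$ at $x$, if there is one. The differences $r^{x,a}-r$ generate the direction of $F_j$. Indeed, suppose $d$ is in that direction and its first nonzero entry is at $x$. Then $r+d$ shows that $r^{x,a}$ exists for $a=r(x)+d(x)$, and subtracting $r^{x,a}-r$ from $d$ clears that entry without changing earlier ones.

The near solutions passing through $q$ form the coset $\prod_xq(x)\times\prod_jF_j$, for which we now have a point and generators. The set $E_q$ is its image under the group homomorphism with coordinates $r_j(x)-s(x)$.
\end{proof}

\begin{algorithm}[ht]
\caption{Decide $\cc{I}$, given a set $Z$ of variables with central potatoes.}\label{centralalg}
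\begin{algorithmic}[1]
\State Form $\cc{I}/\mu$. If it has no solution, {\bf return} NO.
\State Find a Bulatov solution, $q^*$, of $\cc{I}/\mu$.
\State Find generators for $H_{q^*}$.
\State Find a set, $G$, witnessing the forks of $\sol(\cc{I}/\mu)$.
\State Find $v_g\in E_g$ for each $g\in G$.
\If{$0$ belongs to the right side of \eqref{erroreq}}
\State {\bf return} YES
\Else
\State {\bf return} NO
\EndIf
\end{algorithmic}
\end{algorithm}

\begin{cor}\label{centralcor}
Algorithm~\ref{centralalg} decides $\cc{I}$. It runs in polynomial time, apart from polynomially many calls which decide restrictions of $\cc{I}/\mu$ or of its doublings.
\end{cor}

\begin{proof}
Correctness is Proposition~\ref{centralprop}. Line 2 follows Definition~\ref{bulatovdfn}, and lines 3 and 5 use Lemma~\ref{fibrelem}. For line 4, to test a possible fork $(i,a,b)$, double $\cc{I}/\mu$ along $\{x_1,\dots,x_{i-1}\}$ and restrict the two copies of $x_i$ to $\{a\}$ and $\{b\}$. A solution of this instance is a pair witnessing the fork, and one can be found by self-reduction. Line 6 is Gaussian elimination, carried out separately for each prime.
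\end{proof}

\section{A proof of Theorem~\ref{mainthm}}\label{mainsection}

Let $m$ be the largest size of a potato of $\cc{I}$. The \emph{rank} of $\cc{I}$ is $2m$ if all potatoes of size $m$ are central, and $2m+1$ otherwise. The rank is at most $2|A|+1$. Restriction does not increase it, and neither does splitting along nonzero congruences, since in both cases every potato which changes gets smaller.

In Algorithm~\ref{mainalg}, to \emph{shrink} $D_x$ to a subuniverse $L$ means the following. If $L=D_x$, do nothing. If $L$ is empty, return NO. Otherwise, restrict $D_x$ to $L$ and go back to line 6. All auxiliary instances, including those in Algorithm~\ref{centralalg}, are decided by recursive calls.

\begin{algorithm}[ht]
\caption{Decide an instance, $\cc{I}$, using list queries.}\label{mainalg}
\begin{algorithmic}[1]
\State Let $m$ be the largest size of a potato of $\cc{I}$.
\State If $m=1$, query each constraint once and {\bf return} the answer.
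\If{all potatoes of size $m$ are central}
\State {\bf return} the output of Algorithm~\ref{centralalg} with $Z=\{x:|D_x|=m\}$.
\EndIf
\State Split, along nonzero congruences, each variable whose potato has size $m$ and is not subdirectly irreducible.
\State If $\cc{I}$ now has rank less than $2m+1$, {\bf return} the output of a recursive call on $\cc{I}$.
\State Compute the relations $R_{xy}$ of Section~\ref{consistencysection}.
\For{$x\in X$}
\State Shrink $D_x$ to $\pr_1R_{xx}$.
\EndFor
\For{$x\in X$, each proper congruence $\sigma$ on $\algd_x$, and $y\in W(x,\sigma)$}
\State Shrink $D_y$ to $\pr_y\sol(\cc{I}^+|_{W(x,\sigma)})$.
\EndFor
\State Let $Y=\{x:|D_x|=m\text{ and }\algd_x\text{ is not central}\}$, and define $\mu$ as in Proposition~\ref{noncentralprop}.
\For{$x\in X$}
\State Shrink $D_x$ to the union of the classes in $\pr_x\sol(\cc{I}^+/\mu)$.
\EndFor
\State {\bf return} YES
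\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{mainthm}(1)]
We first check that every recursive call is made on an instance of smaller rank. In line 4 the rank is $2m$. Each potato of size $m$ is divided by a nonzero congruence, so by Corollary~\ref{centralcor} the calls involve only potatoes of size less than $m$. From line 5 on, the rank of the input is $2m+1$. The call in line 6 has smaller rank by its condition. The calls in line 11 involve only potatoes of size less than $m$, by Lemma~\ref{irreducible}(1). In line 12, a potato of size $m$ is one which has been neither split nor shrunk, so it is subdirectly irreducible and $\mu$ is defined. Every potato of $\cc{I}^+/\mu$ is central or has size less than $m$, so the calls in line 14 have rank at most $2m$.

We now prove correctness by induction on the rank. Line 2 is clearly correct, and line 4 is correct by Corollary~\ref{centralcor}. Splitting preserves the existence of a solution. The sets in lines 9, 11, and 14 are subuniverses which contain the value of every solution at the variable concerned, so shrinking loses no solutions.

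It remains to consider line 15, which is reached only after a pass in which nothing shrinks. By line 9, $\cc{I}$ is then consistent, and $\cc{I}^+$ is cycle-consistent by Lemma~\ref{paths}. By line 11 and Lemma~\ref{irreducible}(2), $\cc{I}^+$ is irreducible. By line 14, $\sol(\cc{I}^+/\mu)$ is subdirect. Proposition~\ref{noncentralprop} shows that $\cc{I}^+$ has a solution, and so does $\cc{I}$.

For the running time, let $N$ be the size of $\cc{I}$. Line 5 increases the size by at most a constant factor. Each return to line 6 removes an element from a potato, so there are $O(N)$ passes. The relations $R_{xy}$ are computed afresh in each pass, and $\cc{I}^+$ has size $O(N^2)$. Thus one call takes polynomially many steps and makes polynomially many recursive calls, each on an instance of size $O(N^2)$. A list query in a recursive call is translated in polynomial time into at most one list query of the caller. The depth of the recursion is at most $2|A|+1$, which is a constant, so the total number of steps and queries is polynomial. A solution, when there is one, is found by self-reduction.
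\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}(2)]
By Theorem~\ref{taylorfacts}(2), there are $\algb\leq\alga$ and a homomorphism, $\varphi$, from $\algb$ onto an algebra with universe $\{0,1\}$ whose operations are projections. For every $U\subseteq\{0,1\}^n$, its coordinatewise preimage, $\widehat U\subseteq B^n$, is a subuniverse of $\alga^n$. The instance with $n$ variables and the two constraints $\widehat U_1$ and $\widehat U_2$ has a solution exactly when $U_1\cap U_2\neq\varnothing$.

Suppose one player knows $U_1$ and another knows $U_2$. Using shared random bits, they can both simulate a query algorithm, with each query answered by one bit from the player who holds that relation. This solves set disjointness on a universe of size $2^n$. Any protocol doing so with error at most $1/3$ uses $\Omega(2^n)$ bits \cite{ks}.
\end{proof}

The same simulation applies to the algorithm of part (1). Hence two players holding subuniverses of $\alga^n$ can decide whether they intersect with polynomially many bits of communication if and only if $\alga$ has a Taylor term operation.

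\section{A proof of Corollary~\ref{maincor}}\label{corsection}

We first remove the assumptions that the operation is idempotent and known in advance.

\begin{prop}\label{uniformprop}
For every finite set $D$, there is one polynomial time algorithm, using list queries, which solves every instance over $D$ whose relations have a common Siggers polymorphism.
\end{prop}

\begin{proof}
Suppose first that the polymorphism, $s$, is known. Put $u(x)=s(x,x,x,x)$, and choose $t\geq1$ so that $e=u^t$ satisfies $e\circ e=e$. Let $B=e(D)$. Since $e$ is a polymorphism, the instance has a solution if and only if it has one with values in $B$. The polymorphism $s'=u^{2t-1}\circ s$ takes its values in $B$, satisfies the Siggers identity, and has $s'(x,x,x,x)=e(x)=x$ for $x\in B$. Thus $(B;s')$ is an idempotent algebra with a Taylor operation, and each relation $R\cap B^r$ is a subuniverse of one of its powers. List queries to $R\cap B^r$ are list queries to $R$, so Theorem~\ref{mainthm}(1) applies.

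There are only finitely many Siggers operations on $D$. Run the algorithm for each of them, abandoning any run which exceeds its time bound or reaches an undefined step. Check each proposed solution with one query per constraint. Output a verified solution if there is one, and NO otherwise. This is correct because at least one run uses a true polymorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
For (1), we need only answer list queries in polynomial time. For a nondeterministic automaton, compute in turn the sets of states reachable by words in $L_1\times\dots\times L_i$, and check whether the last of these contains an accepting state. Ordered decision diagrams and unions of products convert directly into such automata. For a context-free grammar, test whether its intersection with the regular language $L_1L_2\cdots L_r$ is empty. Now apply Proposition~\ref{uniformprop}.

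For (2), choose for each Siggers operation on $D$ a relation of $\Gamma$ which it fails to preserve. These relations form a finite set, $\Gamma_0$, with no Siggers polymorphism. Then $\csp(\Gamma_0)$ is ${\bf NP}$-complete by \cite{bjk,siggers,kmm}.

For the last statement, let $\Lambda\subseteq D^*$ be regular and take $\Gamma=\{\Lambda\cap D^r:r\geq1\}$. The automatic problem is in ${\bf NP}$. It is in ${\bf P}$ in case (1), and it contains $\csp(\Gamma_0)$ in case (2).
\end{proof}

We finish the section with valued constraints. A \emph{valued instance} asks for the minimum of a sum of cost functions $f_j:D^{r_j}\to\bb{Q}\cup\{\infty\}$, each applied to a tuple of variables. An $\ell$-ary \emph{fractional polymorphism} of $f$ is a probability distribution on $\ell$-ary operations, $g$, such that
$$\bb{E}_g\,f\big(g({\bf a}_1,\dots,{\bf a}_\ell)\big)\leq\frac1\ell\sum_{i=1}^\ell f({\bf a}_i)$$
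for all tuples ${\bf a}_i$. It is \emph{cyclic} if $\ell\geq2$ and every $g$ in its support is invariant under cyclic shifts of its arguments. It is \emph{idempotent} if every such $g$ is. For finite languages in which variables can be fixed to constants, having such a fractional polymorphism is the known dividing line between ${\bf P}$ and ${\bf NP}$-hardness \cite{ko,kkr,bulatov17,zhuk20}.

A \emph{weighted query} to $f$ names functions $u_1,\dots,u_r:D\to\bb{Q}\cup\{\infty\}$, and returns the minimum of $f({\bf a})+\sum_iu_i(a_i)$ together with a minimizer. For a cost function computed by a $(\min,+)$ weighted automaton, this is a shortest path computation.

\begin{cor}\label{valuedcor}
Fix $D$. Suppose the cost functions of a valued instance have a common idempotent cyclic fractional polymorphism, and can be accessed through weighted queries. Then an optimal assignment can be found in time polynomial in the size of the instance and in a given bound on the bit length of the finite costs.
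\end{cor}

\begin{proof}
As before, we may remove repeated variables using equality constraints. An operation in the support of the fractional polymorphism is a Taylor operation. It preserves the singletons and the relations $R_j=\{{\bf a}:f_j({\bf a})<\infty\}$. Weighted queries to $f_j$ answer list queries to $R_j$. By Theorem~\ref{taylorfacts}(1) and Proposition~\ref{uniformprop}, we can therefore compute, for each $x$, the set $L_x$ of values that $x$ takes in assignments of finite cost. If these sets are empty, every assignment has infinite cost.

Otherwise, consider the basic linear programming relaxation with each $x$ restricted to $L_x$. It chooses a distribution on each $L_x$ and on each $R_j\cap\prod_{x\in X_j}L_x$, with matching marginals, so as to minimize the total expected cost. Kolmogorov, Krokhin, and Rol\'inek \cite{kkr} proved that, in the presence of a cyclic fractional polymorphism, the value of this restricted relaxation is the optimum of the instance. Its dual maximizes $\sum_jz_j+\sum_xz_x$ subject to
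\begin{align*}
z_j+\sum_{x\in X_j}y_{j,x}(a_x)&\leq f_j({\bf a})&&\Big({\bf a}\in R_j\cap\prod_{x\in X_j}L_x\Big),\\
z_x&\leq\sum_{j:\,x\in X_j}y_{j,x}(a)&&(a\in L_x).
\end{align*}
The dual has polynomially many variables, and one weighted query for each $j$ finds a violated inequality of the first kind if there is one. Its value can thus be computed by the ellipsoid method \cite{gls}. Fixing a variable to a constant preserves the hypothesis, by idempotence, so self-reduction gives an optimal assignment.
\end{proof}

\section{Concluding remarks}

The Bulatov solution cannot be left out of Algorithm~\ref{centralalg}. Let $k=3$ and $n\geq2$. Give $y_1,\dots,y_n$ the potato $(\{0,1\};\max)$, give $x$ the potato $\bb{Z}_2$, and take $Z=\{x\}$. Impose two constraints. The first says that $x=0$ unless $y_1=\dots=y_n=1$, and the second says that $x=1$. Both are subuniverses, and the instance has a solution. We may identify $Q$ with $\{0,1\}^n$, and its forks are witnessed by the tuples with at most one $1$. For each of these tuples, and indeed for every $q\neq(1,\dots,1)$, we have $E_q=\{(0,1),(1,0)\}$. The errors found at the forks therefore never generate $0$. The missing direction appears only over $(1,\dots,1)$, which is the Bulatov solution.

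Nor can list queries be weakened to queries which ask whether a partial assignment extends to a tuple of the relation. Let $\alga=(\{0,1,2\};\min)$, and let $R\subseteq A^n$ consist of the tuples with at least one entry $0$. For each $t\in\{1,2\}^n$, both $R$ and $R\cup\{t\}$ are subuniverses. After adding the constraints $x_i\in\{1,2\}$, the second gives an instance with a solution and the first does not. The only partial assignment on which they differ is $t$ itself, so a deterministic algorithm needs $2^n$ queries of this weaker kind.

The degree of the polynomial in Theorem~\ref{mainthm} grows with $|A|$, and we have made no attempt to optimize it. We leave three questions.

\begin{probs}
Let $\alga$ be a finite idempotent algebra with a Taylor term operation.
\begin{enumerate}
\item Can the number of list queries be bounded by a polynomial whose degree does not depend on $\alga$?
\item Can two players holding subuniverses of $\alga^n$ always decide whether they intersect using $O(n^2)$ bits of communication?
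\item For which $\alga$ do queries about partial assignments suffice for a polynomial time algorithm?
\end{enumerate}
\end{probs}

\end{document}
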